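\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Sob}{\mathsf{H}}
\newcommand{\jfn}{\mathsf{j}}
\newcommand{\Ld}{\mathbin{\triangleleft}}
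\newcommand{\Rd}{\mathbin{\triangleright}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Rem}{\mathrm{Rem}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Sharp Lognormal Asymptotics of the SHF]{Sharp Lognormal Asymptotics of the Stochastic Heat Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $Z_\e$ be the critical two-dimensional stochastic heat flow with constant data, averaged on scale $\e$, and let $L=\log\e^{-1}$. We prove that $\E Z_\e^z=L^{z(z-1)/2}(\Psi(z)+O(1/L))$ for every complex $z$, where $\Psi$ is entire and positive on the real line. We expand the density of $\log Z_\e$ to all orders throughout the large deviation range, and we couple $\log Z_\e$ with a drifted Brownian motion in the time $\log L$ so that the difference converges almost surely. We also show that every complex power of $Z_\e$, after renormalization, converges as a random field.
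\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
This paper determines the law of the mass that the Stochastic Heat Flow (SHF) gives to a small region, up to a vanishing relative error. The SHF is a family of random measures $Z_{s,t}=Z^\theta_{s,t}$ on $\R^2\times\R^2$, constructed in \cite{CSZ23}. We use the formulation of \cite{Tsa24}, recalled in Section~\ref{s.axioms}, and fix the coupling constant $\theta\in\R$. Fix also a probability density $\phi$ on $\R^2$ such that
\begin{equation}\label{e.phi}
\int_{\R^2}\phi(x)^2e^{\gamma|x|^2}\,\dd x<\infty\quad\text{for some }\gamma>0,
\end{equation}
for example a Gaussian or the uniform density on a disc. With $\phi_\e(x):=\e^{-2}\phi(x/\e)$, set
\[
Z_\e(y):=\int_{\R^4}Z_{0,1}(\dd x,\dd x')\,\phi_\e(x-y),\qquad H_\e(y):=\log Z_\e(y).
\]
By time reversal, putting the test function on $x'$ gives a process with the same law. Throughout, $Z_\e:=Z_\e(0)$, $H_\e:=H_\e(0)$, and
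\[
L:=\log\e^{-1},\qquad \sigma^2:=\log\log\e^{-1},\qquad a=a(z):=\tfrac12z(z-1).
\]

For Gaussian $\phi$, Gu and Tsai \cite{GT26} proved that $(H_\e+\frac{1+\alpha_\e}{2}\sigma^2)/\sigma$ converges in law to a standard Gaussian, for some $\alpha_\e\to0$. Liu and Xie \cite{LX26} then showed, for the disc, that $\E Z_\e^\lambda$ lies between two constant multiples of $L^{a(\lambda)}$ for each real $\lambda$. Our first result gives the exact asymptotics in the whole complex plane.

\begin{thm}\label{t.moment}
There is an entire function $\Psi=\Psi^\theta$, independent of $\phi$ and strictly positive on $\R$, such that, as $\e\to0$ and uniformly for $z$ in compact subsets of $\C$,
\begin{equation}\label{e.main}
\E Z_\e^{z}=L^{z(z-1)/2}\big(\Psi(z)+O(1/L)\big).
\end{equation}
\end{thm}

This is mod-Gaussian convergence in the sense of \cite{JKN11,FMN16}. The error $O(1/L)$ cannot be improved in general, because dilating $\phi$ shifts $L$ by a constant and leaves $\Psi$ unchanged. We have $\Psi(0)=\Psi(1)=1$ and $\Psi(2)=2\int_0^\infty e^{\theta v}\Gamma(v+1)^{-1}\dd v$. We do not know a closed formula for $\Psi$.

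The same function describes the density. Let $g_\e$ be the density of $N(-\sigma^2/2,\sigma^2)$.

\begin{thm}\label{t.density}
Fix $\Lambda<\infty$ and $n\ge1$. For small $\e$, the law of $H_\e$ has a density $f_\e$ on the set of points $x=(\lambda-\frac12)\sigma^2$ with $|\lambda|\le\Lambda$, and uniformly on this set
\begin{equation}\label{e.density}
\frac{f_\e(x)}{g_\e(x)}=\sum_{m=0}^{n-1}\frac{(-1)^m\,\Psi^{(2m)}(\lambda)}{m!\,(2\sigma^2)^m}+O(\sigma^{-2n}).
\end{equation}
\end{thm}

In particular, the theorem of Gu and Tsai holds with $\alpha_\e=0$, as suggested in \cite[Remark~1.10]{LX26}, and it holds in total variation.

\begin{cor}\label{c.main}
The following hold as $\e\to0$.
\begin{enumerate}
\item[(a)] The $n$th cumulant of $H_\e$ is $a^{(n)}(0)\sigma^2+(\log\Psi)^{(n)}(0)+O(1/L)$. In particular, $\E H_\e=-\frac12\sigma^2+\Psi'(0)+O(1/L)$.
\item[(b)] The total variation distance to $N(0,1)$ is $O(\sigma^{-1})$ for $(H_\e+\frac12\sigma^2)/\sigma$, and $O(\sigma^{-3})$ for $(H_\e-\E H_\e)/\sqrt{\Var H_\e}$.
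\item[(c)] For each $\lambda>0$,
\[
\P\big[Z_\e>L^{\lambda-1/2}\big]\sim\frac{\Psi(\lambda)\,L^{-\lambda^2/2}}{\lambda\sqrt{2\pi\log L}},\qquad
\P\big[Z_\e<L^{-\lambda-1/2}\big]\sim\frac{\Psi(-\lambda)\,L^{-\lambda^2/2}}{\lambda\sqrt{2\pi\log L}}.
\]
\end{enumerate}
\end{cor}

The next result describes all scales $\e$ at once.

\begin{thm}\label{t.path}
Assume that $r\mapsto\phi(rx)$ is nonincreasing on $(0,\infty)$ for every $x$. On an extension of the probability space there are a standard Brownian motion $B$ and a real random variable $X$ such that almost surely, for every $\delta>0$,
\[
H_\e=B(\log\log\e^{-1})-\tfrac12\log\log\e^{-1}+X+O(L^{-1/2+\delta})\qquad\text{as }\e\to0.
\]
\end{thm}

The fluctuation theorems of Brownian motion thus transfer to $H_\e$. For instance, almost surely the ratio $(H_\e+\frac12\sigma^2)/\sqrt{2\sigma^2\log\log\sigma^2}$ has upper limit $1$ and lower limit $-1$.

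\subsection{Challenge caused by cancellation}
For $z=\lambda+\ii b$, the factor $|L^{a(z)}|$ in \eqref{e.main} is smaller than $\E|Z_\e^z|$ by the order $L^{-b^2/2}$. The method of \cite{GT26} compares $Z_\e$ with a product of independent factors, one for each time scale, and controls the ratio with high probability. Such a comparison cannot detect $\Psi$. An approximation of $Z_\e^z$ within a fixed power of $1/L$ would not suffice either, since its error exceeds the main term once $b$ is large. We need an expansion that is accurate to every power of $1/L$ and keeps the cancellation in each term.

We obtain it from an exponential loss of memory between time scales. The interaction of two scales is measured by a cross ratio of four partition functions, and hence by a $2\times2$ determinant. Even moments of this determinant are matrix elements of the delta-Bose semigroup on functions that are antisymmetric in pairs of particles. On such functions, the semigroup contracts by a fixed factor at every small scale.

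\subsection{Toward KPZ}
The field $H_\e(\cdot)-\E H_\e$ was recently shown in \cite{KPZ26} to converge, for heat kernel averages, to a random distribution called the Critical 2D KPZ Process. Our expansion constructs all the exponentials of this field. Write $\Sob^{-\nu}$ for the $L^2$-based Sobolev space of order $-\nu$ on $\R^2$.

\begin{thm}\label{t.field}
For each $z\in\C$ there is a random distribution $\cV_z$ on $\R^2$, independent of the choice of $\phi$, with the following property. For all $q<\infty$, $\nu>0$, and $\psi\in C_c^\infty(\R^2)$, locally uniformly in $z$,
\[
\big\Vert\psi\cdot\big(L^{-z(z-1)/2}Z_\e(\cdot)^z-\cV_z\big)\big\Vert_{L^q(\P;\Sob^{-\nu})}=O(1/L).
\]
The map $z\mapsto\psi\cV_z$ is entire, $\E\cV_z=\Psi(z)$, and $\cV_z$ is a nonnegative measure when $z$ is real.
\end{thm}

Here $\cV_1=Z_{0,1}(\cdot,\R^2)$ is the SHF itself. Since $L^{-a(z)}Z_\e^z=\exp(z(H_\e+\frac12\sigma^2)-\frac12z^2\sigma^2)$, Cauchy's formula at $z=0$ shows that every Wick power, with variance $\sigma^2$, of $H_\e(\cdot)+\frac12\sigma^2$ converges at rate $1/L$. Up to time reversal and the constant $\Psi'(0)$, the first Wick power is the process of \cite{KPZ26} at time one with flat data.

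\subsection{Some related literature}
Lognormal limits with bounded variance were found in the subcritical regime in \cite{CSZ17}. They were derived from a product over time scales in \cite{CD25}, and extended toward criticality in \cite{CSZ25}.

At criticality, the exponent $a(\lambda)$ was identified up to $o(1)$ for integer $\lambda$ in \cite{LZ24} and for $\lambda\in(0,1)$ in \cite{Hua26}; the latter paper also gives a local large deviation principle. Uniform upper bounds on fractional moments appear in \cite{BTZ26}, and the size-biased mass is studied in \cite{GN26}. The sharpest earlier moment estimates that we know are the bounds up to constants in \cite[Theorem~1.8]{LX26}, which also give $\E H_\e=-\frac12\sigma^2+O(1)$.

Several of our tools come from earlier work. The geometric time scales are those of \cite{GT26}. Negative moments and log-concavity come from \cite{LX26}, which builds on Ehrhard's inequality and on a convexity theorem of Chen \cite{Che26}. The work \cite{KPZ26} compares two initial conditions evolved in the same disorder through a factorization at two times; this is the closest precedent for our cross ratios. Controlling projective distances through an exterior square is classical for products of random matrices \cite{BL85}.

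\subsection{Outline of proof}
Let $Y_k$ be the partition function in which the disorder before time $e^{1-k}$ is averaged out. We derive an exact expansion
\[
Y_{k+1}^z=G\,Y_k^z+\sum_{i\le k}Y_i^z\,\Xi_i+\Rem,\qquad G=1+\frac{a(z)}k+O(k^{-2}).
\]
Each $\Xi_i$ is independent of $Y_i$ and has mean $O(k^{-2}e^{-c(k-i)})$, and the remainder is smaller than any prescribed power of $1/k$. A second expansion of this form passes from $Y_k$ to $Z_\e$ when $k\approx2L$.

Taking expectations gives a recursion that implies Theorem~\ref{t.moment}. It also gives, for all $\Lambda,K\ge1$, a constant $C$ such that
\begin{equation}\label{e.strip}
|\E Z_\e^z|\le C(1+|z|)^C\,L^{\max\{\re a(z),\,-K\}},\qquad|\re z|\le\Lambda .
\end{equation}
Averaging in space instead gives the same recursion in a Banach space, and hence Theorem~\ref{t.field}. Theorem~\ref{t.density} follows from \eqref{e.main} and \eqref{e.strip} by Fourier inversion, with log-concavity used to remove a smoothing. For Theorem~\ref{t.path}, we show that $\log Y_k$ differs from a sum of independent variables by a convergent series.

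\subsection*{Outline of paper}
Section~\ref{s.prelim} collects the inputs and gives the expansion, and Section~\ref{s.errors} bounds its terms. Theorems~\ref{t.moment} and \ref{t.field} are proved in Section~\ref{s.decoupling}, and Theorems~\ref{t.density} and \ref{t.path} in Section~\ref{s.last}. The appendices contain the proofs of Corollary~\ref{c.main} and of two lemmas.

\section{Axiomatic formulation, tools, decoupling expansion}\label{s.prelim}

\subsection{Axiomatic formulation of SHF}\label{s.axioms}
Write $p_t(x):=e^{-|x|^2/2t}/2\pi t$, let $\cP(t)$ be the heat semigroup in any number of variables, and put
\[
f\Ld Z_{s,t}\Rd g:=\int_{\R^4}Z_{s,t}(\dd x,\dd x')f(x)g(x').
\]
Let $\sF_{[s,t]}$ be the $\sigma$-algebra generated by the flow within $[s,t]$. We use the following properties from \cite[Section~1]{Tsa24}.

The flow is continuous and satisfies a Chapman--Kolmogorov equation $Z_{s,t}\bullet Z_{t,u}=Z_{s,u}$. The $\sigma$-algebras of intervals with disjoint interiors are independent, and the law is invariant under shifts of space and time. For every $n$, the measure $\E Z_{s,t}^{\otimes n}$ has density $\cQ^{[n]}(t-s,x,x')$. This is the kernel of the delta-Bose semigroup of the particles $[n]=\{1,\dots,n\}$, constructed in \cite{GQT21}. It is nonnegative and symmetric, it commutes with permutations of the particles, and it is the heat kernel when $n=1$. Finally, $Z$ is the limit in law of the stochastic heat equation with spatially mollified noise.

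For $I\subset[n]$, let $\cQ^I$ and $\cP^I$ act only on the variables in $I$, and set
\[
\cW^I(u):=\sum_{I'\subset I}(-1)^{|I\setminus I'|}\cQ^{I'}(u)\,\cP^{I\setminus I'}(u).
\]
Thus $\cW^{[n]}$ gives the $n$th moment of $Z-\E Z$.

The product $\bullet$ is a limit, in every $L^n(\P)$, of mollified products. Expectations therefore factor across time intervals; see \cite[Section~2.2]{GT26}. We use this in two ways. First, conditioning $f\Ld Z_{s,u}\Rd g$ on $\sF_{[0,t]}$ replaces $Z_{t,u}$ by the heat kernel, and conditioning on $\sF_{[t,1]}$ does the same to $Z_{s,t}$, where $0\le s\le t\le u\le1$. Second, let $s_0\le s_1\le s_2\le s_3$, $I,I'\subset[n]$, and $f_l\ge0$. Put $s(l):=s_0$ for $l\in I$ and $s(l):=s_1$ otherwise. Put $t(l):=s_3$ for $l\in I'$ and $t(l):=s_2$ otherwise. Then
\begin{equation}\label{e.mixed}
\E\prod_{l=1}^nf_l\Ld Z_{s(l),t(l)}\Rd1=\Big\langle\cQ^I(s_1-s_0)\bigotimes_{l=1}^nf_l,\ \cQ^{[n]}(s_2-s_1)\,\cQ^{I'}(s_3-s_2)1\Big\rangle,
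\end{equation}
where $\ip{\cdot,\cdot}$ is the Lebesgue pairing. Test functions without compact support are reached by monotone convergence.

\subsection{Notation and tools}
We write $\norm{\cdot}_q$ for the $L^q(\P)$ norm. The variable $z$ ranges over a strip $|\re z|\le\Lambda$. Constants $C<\infty$ and $c>0$ change from line to line. They may depend on $\theta$, $\phi$, and fixed parameters such as $\Lambda,q,n,r,K$, but never on $\e$, $z$, or the indices $i,j,k,l$. We write
\[
A\lesssim A'\qquad\text{for}\qquad A\le C(1+|z|)^CA'.
\]
Since $k/j\le1+k-j$ for $1\le j\le k$, any power of $k/j$ or of $1+k-j$ can be absorbed into $e^{-c(k-j)}$ by decreasing $c$. We do so without comment.

Let $\cH_t:=L^2(\R^{2n},p_t^{\otimes n}\dd x)$, and let $\cH_t^*:=L^2(\R^{2n},\dd x/p_t^{\otimes n})$ be its dual. Note that $\norm{1}_{\cH_t}=\norm{p_t^{\otimes n}}_{\cH_t^*}=1$. A symmetric kernel has the same norm from $\cH_t$ to $\cH_s$ as from $\cH_s^*$ to $\cH_t^*$. The products of Hermite polynomials form an orthonormal basis of $\cH_t$, and Mehler's formula says that
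\begin{equation}\label{e.mehler}
\begin{gathered}
\cP(t-s)\text{ maps each basis element of $\cH_t$ of total degree $d$}\\
\text{to $(s/t)^{d/2}$ times the corresponding basis element of $\cH_s$.}
\end{gathered}
\end{equation}
The following lemma is proved in Appendix~\ref{a.moments}.

\begin{lem}\label{l.op}
Let $0<u\le1$ and $s+\frac34u\le t\le4s$, and put $\ell:=1+\log u^{-1}$. As operators from $\cH_t$ to $\cH_s$,
\[
\norm{\cP(u)}\le C,\qquad\norm{\cQ^{[n]}(u)-\cP(u)}\le C/\ell,\qquad\norm{\cW^{[n]}(u)}\le C\ell^{-\lceil n/2\rceil}.
\]
\end{lem}

We also use the following result of Liu and Xie \cite[Section~1.2 and Theorem~1.6]{LX26}. Let $f\in C_c(\R^2)$ be a probability density and $X=f\Ld Z_{s,t}\Rd1$. Then
\begin{equation}\label{e.LX}
\E X^{-q}\le(\E X^2)^{q(q+1)/2}\ \text{ for }q>0,\qquad x\mapsto\P[\log X\le x]\ \text{ is log-concave.}
\end{equation}
For the second assertion they prove the stronger Ehrhard property: the distribution function is the standard normal distribution function composed with a concave function. Both assertions in \eqref{e.LX} pass to $L^2(\P)$ limits of $X$, the first by Fatou's lemma and the second by convergence at continuity points.

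Now let
\[
t_k:=e^{1-k},\qquad Y_{j,k}:=p_{t_k}\Ld Z_{t_k,t_j}\Rd1\quad(1\le j\le k),\qquad Y_k:=Y_{1,k},
\]
so that $Y_{k,k}=1$. We extend $Y_{j,k}$ backward in time in two ways, which we treat together. Let $k(\e)$ be the largest $k$ with $t_k\ge2\e^2/\gamma$, so that $k(\e)=2L+O(1)$. For $1\le j\le k$, define
\begin{align*}
&\text{Case I:}&&k\ge1,&&V_j:=Y_{j,k+1},&&\rho:=k^{-1/2};\\
&\text{Case II:}&&k=k(\e),&&V_j:=\phi_\e\Ld Z_{0,t_j}\Rd1,&&\rho:=1.
\end{align*}
Thus $V_1$ is $Y_{k+1}$ in Case I and $Z_\e$ in Case II. In Case II, \eqref{e.phi} gives
\begin{equation}\label{e.phinorm}
\norm{\phi_\e}_{\cH_{t_k/4}^*}^2=\frac{\pi t_k}{2\e^2}\int\phi(x)^2e^{2\e^2|x|^2/t_k}\dd x\le C.
\end{equation}

\begin{lem}\label{l.basic}
In both cases, \eqref{e.LX} holds for $X=Y_{j,k}$ and $X=V_j$, and for every $q<\infty$,
\begin{gather}
\norm{Y_{j,k}^{\pm1}}_q+\norm{V_j^{\pm1}}_q\le C(k/j)^C,\label{e.apriori}\\
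\norm{Y_{j,k}-Y_{j+1,k}}_q\le Cj^{-1/2}(k/j)^C\quad(j<k),\qquad\norm{V_k-1}_q\le Ck^{-1/2}.\label{e.incr}
\end{gather}
Moreover, $G:=\E V_k^z$ satisfies
\begin{equation}\label{e.G}
|G-1-a/k|\lesssim k^{-2}\ \text{ in Case I},\qquad|G-1|\lesssim k^{-1}\ \text{ in Case II}.
\end{equation}
\end{lem}

\begin{proof}
Let $\cQ_i:=\cQ^{[n]}(t_i-t_{i+1})$, viewed as a map from $\cH_{t_i}$ to $\cH_{t_{i+1}}$. By \eqref{e.mehler} and Lemma~\ref{l.op}, $\norm{\cQ_i}\le1+C/i$. Hence
\[
\E Y_{j,k}^n=\ip{p_{t_k}^{\otimes n},\cQ_{k-1}\cdots\cQ_j1}\le C(k/j)^C.
\]
For $V_j$ in Case II there is one more factor, $\cQ^{[n]}(t_k):\cH_{t_k}\to\cH_{t_k/4}$. It is bounded by Lemma~\ref{l.op}, and we pair it with \eqref{e.phinorm}. For $n=2$, these estimates show that $Y_{j,k}$ and $V_j$ depend continuously in $L^2(\P)$ on the initial test function, measured in the relevant dual norm. Approximation by densities in $C_c$ gives \eqref{e.LX}, and then the negative moments in \eqref{e.apriori}.

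By \eqref{e.mixed}, $\E(Y_{j,k}-Y_{j+1,k})^n=\ip{p_{t_k}^{\otimes n},\cQ_{k-1}\cdots\cQ_{j+1}\cW^{[n]}(t_j-t_{j+1})1}$. Taking $n$ even gives the first bound in \eqref{e.incr}. In the same way, $|\E(V_k-1)^n|\le Ck^{-\lceil n/2\rceil}$ for every $n$, which gives the second.

Since $\E V_k=1$, Taylor expansion to third order, with the remainder bounded by \eqref{e.apriori} and \eqref{e.incr}, yields $|G-1-a\,\E(V_k-1)^2|\lesssim k^{-2}$. This proves \eqref{e.G} in Case II. For Case I, the two-particle formula (\eqref{e.diagram} below) gives
\begin{equation}\label{e.second}
\E(Y_{j,k}-1)^2=\int_{t_k}^{t_j}J(t_j-s)\frac{\dd s}s,\qquad J(u):=\int_0^\infty\frac{u^ve^{\theta v}}{\Gamma(v+1)}\dd v.
\end{equation}
As $|1/\Gamma(v+1)-1|\le Cv$, we have $J(u)=w^{-1}+O(w^{-2})$ when $w:=\log u^{-1}-\theta\ge1$. Therefore
\[
\E(Y_{k,k+1}-1)^2=\int_{1/e}^1J\big(t_k(1-s)\big)\frac{\dd s}s=\frac1k+O(k^{-2}).\qedhere
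\]
\end{proof}

\subsection{Decoupling expansion}
Fix either case. For $1\le i\le j\le k$, define
\[
R_j:=\frac{V_j}{Y_{j,k}},\qquad S_{i,j}:=\frac{Y_{i,j}Y_{j,k}}{Y_{i,k}}.
\]
Then $R_k=V_k$ and $S_{j,j}=1$. Set
\[
U_j:=R_j^z-R_{j+1}^z\quad(j<k),\qquad U_k:=V_k^z-G,\qquad T_{i,j}:=S_{i+1,j}^z-S_{i,j}^z\quad(i<j),
\]
and define recursively
\[
\Theta_i^0:=U_i,\qquad\Theta_i^{m+1}:=\sum_{i<j\le k}T_{i,j}\Theta_j^m.
\]

\begin{prop}\label{p.expansion}
For every integer $r\ge1$,
\begin{equation}\label{e.expansion}
V_1^z=G\,Y_k^z+\sum_{i=1}^kY_i^z\,\Xi_i+\Rem,
\end{equation}
where $\Xi_i:=Y_{i,k}^z\sum_{m<r}\Theta_i^m$ and $\Rem:=Y_k^z\sum_{i\le k}\Theta_i^r$. The variable $\Xi_i$ is independent of $Y_i$.
\end{prop}

\begin{proof}
Telescoping gives $V_1^z=Y_k^zR_1^z=GY_k^z+Y_k^z\sum_j\Theta_j^0$. It also gives $\sum_{i<j}T_{i,j}=1-S_{1,j}^z$, that is,
\[
Y_k^z=Y_j^zY_{j,k}^z+Y_k^z\sum_{i<j}T_{i,j}.
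\]
Multiply by $\Theta_j^m$ and sum over $j$ to get
\[
Y_k^z\sum_j\Theta_j^m=\sum_jY_j^zY_{j,k}^z\Theta_j^m+Y_k^z\sum_i\Theta_i^{m+1}.
\]
Using this for $m=0,\dots,r-1$ proves \eqref{e.expansion}. Finally, $\Xi_i$ is $\sF_{[0,t_i]}$-measurable and $Y_i$ is $\sF_{[t_i,1]}$-measurable.
\end{proof}

\section{Bounding the errors}\label{s.errors}

All the estimates in this section rest on the following bound.

\begin{lem}\label{l.det}
For $1\le j<k$, let $D_j:=V_jY_{j+1,k}-V_{j+1}Y_{j,k}$. For every $q<\infty$,
\[
\norm{D_j}_q\le C\rho\,k^{-1/2}e^{-c(k-j)}.
\]
\end{lem}

\begin{proof}
We may take $q=n$ an even integer. Subtracting the first row from the second, and the first column from the second, we get
\[
D_j=\det\begin{pmatrix}Y_{j+1,k}&Y_{j,k}\\V_{j+1}&V_j\end{pmatrix}=\det\begin{pmatrix}N^{00}&N^{01}\\N^{10}&N^{11}\end{pmatrix},
\]
where $N^{00}=Y_{j+1,k}$, $N^{01}=Y_{j,k}-Y_{j+1,k}$, $N^{10}=V_{j+1}-Y_{j+1,k}$, and $N^{11}=V_j-V_{j+1}-N^{01}$.

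We apply \eqref{e.mixed} with $2n$ particles and $(s_1,s_2,s_3)=(t_k,t_{j+1},t_j)$. Take $(s_0,f)=(t_{k+1},p_{t_{k+1}})$ in Case I and $(s_0,f)=(0,\phi_\e)$ in Case II. For $I,I'\subset[2n]$, multilinearity gives
\begin{equation}\label{e.multi}
\E\prod_{l=1}^{2n}N^{1_I(l)\,1_{I'}(l)}=\ip{F_I,\ \cQ_{k-1}\cdots\cQ_{j+1}F'_{I'}},
\end{equation}
where the $\cQ_i$ act on $2n$ particles and
\[
F_I:=\sum_{A\subset I}(-1)^{|I\setminus A|}\big(\cQ^A(t_k-s_0)f^{\otimes A}\big)\otimes p_{t_k}^{\otimes([2n]\setminus A)},\qquad F'_{I'}:=\cW^{I'}(t_j-t_{j+1})1.
\]
Let $I:=\{2,4,\dots,2n\}$. Let $\Pi$ be the orthogonal projection onto the functions that are antisymmetric in each of the pairs $(x_{2m-1},x_{2m})$, $m\le n$. Expand the $n$ determinants in $D_j^n$, assigning the first row of the $m$th one to particle $2m-1$ and its second row to particle $2m$. Then \eqref{e.multi} gives
\begin{equation}\label{e.detmoment}
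\E D_j^n=2^n\ip{F_I,\ \cQ_{k-1}\cdots\cQ_{j+1}\,\Pi F'_I}.
\end{equation}

We bound the three ingredients. First, Lemma~\ref{l.op} gives $\norm{F'_I}_{\cH_{t_{j+1}}}\le Cj^{-n/2}$.

Second, $\norm{F_I}_{\cH_{t_k}^*}\le C\rho^n$. In Case I we have $\cP(t_k-s_0)f=p_{t_k}$, so $F_I$ is the tensor product of $\cW^I(t_k-t_{k+1})f^{\otimes I}$ and $n$ copies of $p_{t_k}$, and Lemma~\ref{l.op} applies. In Case II each summand of $F_I$ has norm at most $C$, by Lemma~\ref{l.op} and \eqref{e.phinorm}.

Third, each $\cQ_i$ commutes with permutations, so it preserves the range of $\Pi$. A Hermite basis element of total degree less than $n$ is constant in both variables of some pair, so $\Pi$ annihilates it. By \eqref{e.mehler}, the heat semigroup from $\cH_{t_i}$ to $\cH_{t_{i+1}}$ thus has norm at most $e^{-n/2}$ on the range of $\Pi$. By Lemma~\ref{l.op}, the norm of $\cQ_i$ there is at most $e^{-n/2}(1+C/i)$.

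Inserting these bounds in \eqref{e.detmoment} gives $\E D_j^n\le C\rho^nj^{-n/2}(k/j)^Ce^{-n(k-j)/2}$, which proves the lemma.
\end{proof}

Put $\sF_k:=\sF_{[t_k,1]}$ and $\sG_j:=\sF_{[0,t_j]}$. For $j<k$, let
\[
\delta_j:=R_j-R_{j+1}=\frac{D_j}{Y_{j,k}Y_{j+1,k}}.
\]
Lemmas~\ref{l.basic} and \ref{l.det}, with H\"older's inequality, give
\begin{equation}\label{e.delta}
\norm{\delta_j}_q\le C\rho k^{-1/2}e^{-c(k-j)},\qquad\norm{R_j-1}_q\le Ck^{-1/2},\qquad\norm{R_j^{\pm1}}_q\le C(k/j)^C.
\end{equation}
The middle bound uses $R_j-1=V_k-1+\sum_{j\le l<k}\delta_l$.

In Case I we have $\E[V_j|\sF_k]=Y_{j,k}$, and therefore
\begin{equation}\label{e.mart}
\E[\delta_j|\sF_k]=0\qquad\text{in Case I}.
\end{equation}
In that case, $\Delta_{j,k}:=\log R_j-\log R_{j+1}$ is the logarithm of a cross ratio, and \eqref{e.delta} gives
\begin{equation}\label{e.cross}
\Delta_{j,k}=\log\frac{Y_{j,k+1}Y_{j+1,k}}{Y_{j,k}Y_{j+1,k+1}},\qquad\norm{\Delta_{j,k}}_q\le Ck^{-1}e^{-c(k-j)}\qquad(1\le j<k).
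\end{equation}

\begin{lem}\label{l.UT}
In both cases, for $1\le j\le k$ and $q<\infty$,
\begin{gather}
\norm{U_j}_q\lesssim e^{-c(k-j)},\qquad\norm{\E[U_j|\sF_k]}_q\lesssim\rho^2k^{-1/2}e^{-c(k-j)},\qquad|\E U_j|\lesssim\rho^2k^{-1}e^{-c(k-j)},\label{e.U}\\
\norm{T_{i,j}}_q\lesssim k^{-1}(1+k-i)^Ce^{-c(j-i)}\qquad(1\le i<j).\label{e.T}
\end{gather}
\end{lem}

\begin{proof}
The variable $U_k$ is centered, is independent of $\sF_k$, and has bounded moments. So let $j<k$.

We first show that
\begin{equation}\label{e.deltamean}
\norm{\E[\delta_j|\sG_{j+1}]}_q\le C\rho k^{-1}e^{-c(k-j)}.
\end{equation}
Indeed, $\E[V_j|\sG_{j+1}]=V_{j+1}$ and $\E[Y_{j,k}|\sG_{j+1}]=Y_{j+1,k}$, so $\E[D_j|\sG_{j+1}]=0$. Hence
\[
\E[\delta_j|\sG_{j+1}]=\E\Big[\frac{D_j\,(Y_{j+1,k}-Y_{j,k})}{Y_{j,k}\,Y_{j+1,k}^2}\,\Big|\,\sG_{j+1}\Big],
\]
and \eqref{e.deltamean} follows from Lemmas~\ref{l.basic} and \ref{l.det}.

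Next, Taylor's theorem and \eqref{e.delta} give
\[
U_j=z\delta_j+z(R_{j+1}^{z-1}-1)\delta_j+E_j,
\]
with $\norm{E_j}_q\lesssim\rho^2k^{-1}e^{-c(k-j)}$ and $\norm{R_{j+1}^{z-1}-1}_q\lesssim k^{-1/2}(k/j)^C$. This proves the first bound in \eqref{e.U}. The term $E_j$ satisfies the other two bounds. So does the middle term, by \eqref{e.delta} and \eqref{e.deltamean}, because $R_{j+1}$ is $\sG_{j+1}$-measurable and $k^{-1/2}\le\rho$. The term $z\delta_j$ contributes nothing in Case I, by \eqref{e.mart}. In Case II, where $\rho=1$, it satisfies both bounds by \eqref{e.delta} and \eqref{e.deltamean}.

For \eqref{e.T}, note that
\[
\log S_{i+1,j}-\log S_{i,j}=\sum_{l=j}^{k-1}\Delta_{i,l}.
\]
By \eqref{e.cross}, this has $L^{2q}$ norm at most $Cj^{-1}e^{-c(j-i)}$. Now use $j^{-1}\le k^{-1}(1+k-i)$, the bound \eqref{e.apriori}, and the inequality $|x^z-y^z|\le|z|\,|\log x-\log y|\,(x^{\re z}+y^{\re z})$ for $x,y>0$.
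\end{proof}

\begin{prop}\label{p.bounds}
Given $q,K<\infty$, we can choose $r$ in Proposition~\ref{p.expansion} so that
\[
\norm{\Rem}_q\lesssim k^{-K},\qquad|\E\,\Xi_i|\lesssim\rho^2k^{-1}e^{-c(k-i)},\qquad\norm{\Xi_i}_{q'}\lesssim e^{-c(k-i)}\ \text{ for every }q'<\infty.
\]
\end{prop}

\begin{proof}
Each $T_{i,j}$ is $\sF_k$-measurable, so the variables $\E[\Theta_i^m|\sF_k]$ obey the same recursion as the $\Theta_i^m$. Induction on $m$, using Lemma~\ref{l.UT} and H\"older's inequality, shows that for each fixed $m$ and every $q'<\infty$,
\begin{equation}\label{e.Theta}
\norm{\Theta_i^m}_{q'}\lesssim k^{-m}e^{-c(k-i)},\qquad\norm{\E[\Theta_i^m|\sF_k]}_{q'}\lesssim\rho^2k^{-m-1/2}e^{-c(k-i)}.
\end{equation}
Together with \eqref{e.apriori}, this bounds $\norm{\Xi_i}_{q'}$. We also have $\norm{Y_k^z}_{2q}\le Ck^{C_0}$, where $C_0$ depends on $q$ and $\Lambda$ but not on $r$. Any $r\ge C_0+K$ therefore gives the bound on $\Rem$.

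To bound $\E\,\Xi_i$, condition on $\sF_k$. The terms with $m\ge1$ are controlled by \eqref{e.Theta}. The term with $m=0$ equals
\[
\E U_i+\E\big[(Y_{i,k}^z-1)\,\E[U_i|\sF_k]\big].
\]
Summing the first bound in \eqref{e.incr} and using \eqref{e.apriori} gives $\norm{Y_{i,k}^z-1}_2\lesssim k^{-1/2}(1+k-i)^C$. The claim now follows from \eqref{e.U}.
\end{proof}

\section{Decoupling}\label{s.decoupling}

We first solve the recursion produced by the expansion.

\begin{lem}\label{l.rec}
Let $M_k$, $k\ge1$, and $M^\e$ be elements of a complex Banach space, depending on $z$, with $\norm{M_k}\le Ck^C$. Suppose that for every $K$,
\begin{align}
\norm{M_{k+1}-(1+a/k)M_k}&\lesssim k^{-2}\sum_{i\le k}e^{-c(k-i)}\norm{M_i}+k^{-K},&&k\ge1,\label{e.rec1}\\
\norm{M^\e-M_k}&\lesssim k^{-1}\sum_{i\le k}e^{-c(k-i)}\norm{M_i}+k^{-K},&&k=k(\e).\label{e.rec2}
\end{align}
Then $\norm{M^\e}\lesssim L^{\max\{\re a,-K\}}$ for every $K\ge1$. Moreover, locally uniformly in $z$, the limit $M_\infty:=\lim_k(k/2)^{-a}M_k$ exists and $\norm{L^{-a}M^\e-M_\infty}=O(1/L)$.
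\end{lem}

\begin{proof}
Put $\alpha:=\max\{\re a,-K\}$, which is bounded on the strip, and let
\[
m_k:=\max\{1,\ \max_{i\le k}i^{-\alpha}\norm{M_i}\}.
\]
We have $\sum_{i\le k}e^{-c(k-i)}i^\alpha\le Ck^\alpha$ and
\[
|1+a/k|\le1+\alpha/k+|a|^2/k^2\le(1+1/k)^\alpha+(C+|a|^2)/k^2.
\]
So \eqref{e.rec1}, with $K+2$ in place of $K$, gives $m_{k+1}\le(1+d/k^2)m_k$ for some integer $1\le d\lesssim1$. Iterating from $k=d$ yields $\sup_km_k\le e^2m_d\le Cd^C\lesssim1$. Thus $\norm{M_k}\lesssim k^\alpha$, and \eqref{e.rec2} gives $\norm{M^\e-M_{k(\e)}}\lesssim L^{\alpha-1}$. This proves the first claim.

For $z$ in a compact set, choose $K$ so large that $\alpha=\re a$. Since $(1+1/k)^a=1+a/k+O(k^{-2})$, the bound \eqref{e.rec1} now gives
\[
\norm{(k+1)^{-a}M_{k+1}-k^{-a}M_k}\le Ck^{-2}.
\]
Sum over $k$ and use $k(\e)/2=L+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.moment} and of \eqref{e.strip}]
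Let $M_k:=\E Y_k^z$ and $M^\e:=\E Z_\e^z$. Taking expectations in \eqref{e.expansion} and using independence gives
\[
\E V_1^z=G\,M_k+\sum_{i\le k}M_i\,\E\,\Xi_i+\E\,\Rem.
\]
By \eqref{e.G} and Proposition~\ref{p.bounds}, Case I is \eqref{e.rec1} and Case II is \eqref{e.rec2}. Lemma~\ref{l.rec} gives \eqref{e.strip}, and \eqref{e.main} with $\Psi:=M_\infty$. The function $\Psi$ is a locally uniform limit of entire functions that do not involve $\phi$. The value $\Psi(2)=2J(1)$ follows from \eqref{e.second}.

It remains to prove positivity. Let $z$ be real, so that $\Psi(z)\ge0$, and suppose that $\Psi(z)=0$. Then $M_k=O(k^{a-n})$ holds with $n=1$. If it holds for some $n$, then \eqref{e.rec1} shows that the increments of $k^{-a}M_k$ are $O(k^{-n-2})$. Summing them from $k$ to $\infty$ shows that it holds for $n+1$. So $M_k$ decays faster than every power of $k$. This is impossible, because $M_k\ge1/\E Y_k^{-z}\ge ck^{-C}$ by the Cauchy--Schwarz inequality and \eqref{e.apriori}.
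\end{proof}

We turn to the fields. Write $Y_k(y)$, $\Xi_i(y)$, and so on for the variables obtained by centering the initial test functions at $y$. The following lemma is proved in Appendix~\ref{a.space}.

\begin{lem}\label{l.cov}
In both cases, $|\Cov(\Xi_i(y),\Xi_i(y'))|\lesssim k^C\min\{1,t_i/|y-y'|^2\}^c$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{t.field}]
We may assume $q\ge2$ and $\nu<1$. Let $\BB:=L^q(\P;\Sob^{-\nu})$, and put $M_k:=\psi Y_k(\cdot)^z$ and $M^\e:=\psi Z_\e(\cdot)^z$. For any random field $F$, Minkowski's inequality gives
\begin{equation}\label{e.mink}
\norm{\psi F}_\BB\le C\sup_y\norm{F(y)}_q.
\end{equation}
In particular $\norm{M_k}_\BB\le Ck^C$. With $\Xi_i^\circ:=\Xi_i-\E\,\Xi_i$, the expansion reads
\[
\psi V_1^z=G\,M_k+\sum_{i\le k}M_i\,\E\,\Xi_i+\sum_{i\le k}\psi Y_i^z\,\Xi_i^\circ+\psi\,\Rem.
\]
By \eqref{e.G}, Proposition~\ref{p.bounds}, and \eqref{e.mink}, the hypotheses of Lemma~\ref{l.rec} will follow once we show that
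\begin{equation}\label{e.fluct}
\sum_{i\le k}\norm{\psi Y_i^z\,\Xi_i^\circ}_\BB\lesssim e^{-ck}.
\end{equation}

The squared $\Sob^{-\nu}$ norm is the quadratic form of a Bessel kernel, which is bounded by $C|y-y'|^{2\nu-2}$. The fields $Y_i$ and $\Xi_i$ are independent. Hence \eqref{e.apriori} and Lemma~\ref{l.cov}, with its exponent $c$ decreased below $\nu$, give
\[
\E\norm{\psi Y_i^z\,\Xi_i^\circ}_{\Sob^{-\nu}}^2\lesssim k^C\iint|\psi(y)\psi(y')|\,|y-y'|^{2\nu-2}\,\big|\Cov(\Xi_i(y),\Xi_i(y'))\big|\,\dd y\,\dd y'\lesssim k^Ce^{-ci}.
\]
On the other hand, \eqref{e.mink} with $2q$ in place of $q$ bounds the $L^{2q}(\P;\Sob^{-\nu})$ norm by $k^Ce^{-c(k-i)}$, up to the factor allowed by $\lesssim$. Interpolating between the two bounds gives $\norm{\psi Y_i^z\Xi_i^\circ}_\BB\lesssim k^Ce^{-ck}$, which proves \eqref{e.fluct}.

Lemma~\ref{l.rec} now gives convergence at rate $1/L$ to a limit that does not involve $\phi$. The limits for different $\psi$ are consistent, so they define $\cV_z$. By \eqref{e.apriori}, each $M_k$ is an entire $\BB$-valued function of $z$, and hence so is $\psi\cV_z$. The mean is given by Theorem~\ref{t.moment}. For real $z$, the distribution $\cV_z$ is nonnegative and is therefore a measure.
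\end{proof}

\section{The density and the Brownian coupling}\label{s.last}

\begin{proof}[Proof of Theorem~\ref{t.density}]
We first compute a smoothed density. Let $\chi$ be a smooth probability density supported in $[0,1]$ or in $[-1,0]$. Put $\chi_h(y):=h^{-1}\chi(y/h)$ and $\hat\chi(b):=\int\chi(y)e^{-\ii by}\dd y$. Let $x=(\lambda-\frac12)\sigma^2$ with $|\lambda|\le\Lambda+1$, and write $z=\lambda+\ii b$. Fourier inversion gives
\[
I_\chi(x):=\E\big[e^{\lambda(H_\e-x)}\chi_h(H_\e-x)\big]=\frac1{2\pi}\int_\R\hat\chi(hb)\,e^{-zx}\,\E Z_\e^z\,\dd b.
\]
A direct computation shows that
\[
e^{-zx}L^{a(z)}=\sqrt{2\pi}\,\sigma\,g_\e(x)\,e^{-\sigma^2b^2/2}.
\]

For $|b|\ge2$ we have $\max\{\re a(z),-3\}\le a(\lambda)-2$. So \eqref{e.strip} with $K=3$ gives
\[
|e^{-zx}\E Z_\e^z|\le C(1+|b|)^{C_1}\sigma g_\e(x)L^{-2}
\]
for some $C_1\ge1$. Choose $h:=L^{-1/(C_1+1)}$. Since $\hat\chi$ decays rapidly, the range $|b|\ge2$ contributes at most $C\sigma g_\e(x)/L\le Ch\,g_\e(x)$. For $|b|\le2$, use \eqref{e.main} and $\hat\chi(hb)=1+O(h)$. We obtain
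\begin{equation}\label{e.smooth}
I_\chi(x)=g_\e(x)\big(\Psi_\sigma(\lambda)+O(h)\big),\qquad\Psi_\sigma(\lambda):=\frac\sigma{\sqrt{2\pi}}\int_{-2}^2\Psi(\lambda+\ii b)\,e^{-\sigma^2b^2/2}\,\dd b.
\end{equation}
Expanding $\Psi$ at $\lambda$ shows that $\Psi_\sigma(\lambda)$ equals the right side of \eqref{e.density}. In particular, $\Psi_\sigma(\lambda)\ge c$ for small $\e$.

We now remove the smoothing. Let $|\lambda|\le\Lambda$, and let $F$ be the distribution function of $H_\e$, which is log-concave by Lemma~\ref{l.basic}. Apply \eqref{e.smooth} at the point $x-1$, with $\chi$ supported in $[-1,0]$. This gives
\[
F(x-1)\ge ch\,g_\e(x-1)\ge e^{-C\sigma^2}.
\]
So $\log F$ is finite, concave, and nonpositive on $[x-1,\infty)$. Its right derivative $\kappa$ is nonincreasing and satisfies $0\le\kappa\le C\sigma^2$ on $[x-\frac12,\infty)$. On that half-line, $F$ is absolutely continuous with density $f_\e:=\kappa F$. For $0\le y\le h$, it follows that
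\[
f_\e(x+y)\le e^{Ch\sigma^2}f_\e(x),\qquad f_\e(x-y)\ge e^{-Ch\sigma^2}f_\e(x).
\]
Hence $I_\chi(x)\le e^{Ch\sigma^2}f_\e(x)$ when $\chi$ is supported in $[0,1]$, and $I_\chi(x)\ge e^{-Ch\sigma^2}f_\e(x)$ when it is supported in $[-1,0]$. With \eqref{e.smooth}, this gives $f_\e(x)/g_\e(x)=\Psi_\sigma(\lambda)+O(h\sigma^2)$. The error is smaller than every power of $1/\sigma$.
\end{proof}

For Theorem~\ref{t.path} we use Sakhanenko's strong approximation \cite{Sak06}. Let $q>2$, and let $\zeta_1,\dots,\zeta_N$ be independent and centered with finite $q$th moments. Then they can be coupled with independent centered Gaussians $\zeta'_l$ of the same variances so that
\begin{equation}\label{e.sak}
\E\max_{m\le N}\Big|\sum_{l\le m}(\zeta_l-\zeta'_l)\Big|^q\le C_q\sum_{l\le N}\E|\zeta_l|^q,
\end{equation}
where $C_q$ depends only on $q$.

\begin{proof}[Proof of Theorem~\ref{t.path}]
Call a sequence $X_k$ \emph{settled} if almost surely it has a finite limit $X_\infty$ with $X_k-X_\infty=O(k^{-1/2+\delta})$ for every $\delta>0$. By the Borel--Cantelli lemma, this holds whenever $\norm{X_k-X_\infty}_q=O(k^{-1/2})$ for every $q$.

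\emph{Step 1: reduction to an independent sum.} The variables $\eta_k:=\log Y_{k,k+1}$ are independent. In the notation of Case I,
\[
d_k:=\log Y_{k+1}-\log Y_k-\eta_k=\sum_{j<k}\Delta_{j,k}.
\]
This variable is $\sF_{k+1}$-measurable, and $\norm{d_k}_q\le C/k$ by \eqref{e.cross}. The mean value theorem gives
\[
|\Delta_{j,k}-\delta_j|\le|\delta_j|\big(|R_j^{-1}-1|+|R_{j+1}^{-1}-1|\big).
\]
With \eqref{e.delta} and \eqref{e.mart}, this yields $\norm{\E[d_k|\sF_k]}_q\le Ck^{-3/2}$. Apply Burkholder's inequality to the martingale differences $d_k-\E[d_k|\sF_k]$, and the triangle inequality to the conditional means. We find that $\sum_kd_k$ converges in every $L^q$, with tails $O(k^{-1/2})$. So $\log Y_k-\sum_{l<k}\eta_l$ is settled.

\emph{Step 2: Gaussian approximation.} Lemma~\ref{l.basic} gives $\norm{\eta_k}_q\le Ck^{-1/2}$. Differentiating \eqref{e.G} at $z=0$ by Cauchy's formula gives
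\[
\E\eta_k=-\frac1{2k}+O(k^{-2}),\qquad\Var\eta_k=\frac1k+O(k^{-2}).
\]
Apply \eqref{e.sak} to the variables $\zeta_k:=\eta_k-\E\eta_k$, independently on each block $2^n\le k<2^{n+1}$. With exponent $q$, the maximal error in the block has mean at most $C'_q2^{n(1/q-1/2)}$. We use exponents $q_n\to\infty$ that grow so slowly that $C'_{q_n}=2^{o(n)}$. The maximal error then has mean at most $2^{-n/2+o(n)}$, so $\sum_{l<k}(\zeta_l-\zeta'_l)$ is settled. The coupling can be realized on an extension of the space that carries $Z$.

Rescale $\zeta'_l$ to have variance exactly $\log(1+1/l)$. This changes it by $O(l^{-3/2})$ in every $L^q$. The rescaled variables are the increments of a Brownian motion $\tilde B$ between the times $\log l$ and $\log(l+1)$. With Step 1, we conclude that
\[
\log Y_k-\tilde B(\log k)+\tfrac12\log k\quad\text{is settled.}
\]

\emph{Step 3: passage to $Z_\e$.} Put $B(\tau):=\tilde B(\tau+\log2)-\tilde B(\log2)$. We have $\log k(\e)=\sigma^2+\log2+O(1/L)$. By the Borel--Cantelli lemma, almost surely $B$ oscillates by $O(L^{-1/2+\delta})$ over an interval of length $O(1/L)$ around $\sigma^2=\log L$. So the theorem holds with $\log Y_{k(\e)}$ in place of $H_\e$.

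In Case II, \eqref{e.delta} gives $\norm{Z_\e/Y_{k(\e)}-1}_q\le CL^{-1/2}$ for every $q$. Another use of Borel--Cantelli proves the theorem along $\e_n:=e^{-\sqrt n}$. Finally, the hypothesis on $\phi$ makes $\e^2Z_\e$ nondecreasing in $\e$, and $\log(\e_n/\e_{n+1})=O(1/L)$. Hence
\[
H_{\e_{n+1}}-O(1/L)\le H_\e\le H_{\e_n}+O(1/L)\qquad\text{for }\e_{n+1}\le\e\le\e_n,
\]
which completes the proof.
\end{proof}

\appendix

\section{Proof of Corollary~\ref{c.main}}

Part (a) follows by taking logarithms in \eqref{e.main} near $z=0$ and applying Cauchy's formula.

For (c), Markov's inequality and \eqref{e.main} give, for fixed $\mu>0$,
\begin{equation}\label{e.markov}
\P\big[|H_\e+\tfrac12\sigma^2|>\mu\sigma^2\big]\le CL^{-\mu^2/2}.
\end{equation}
Use this with $\mu=\lambda+1$, and integrate \eqref{e.density} with $n=1$ over the remaining part of each tail.

For (b), let $\tilde f$ be the Gaussian density with the same mean and variance as $H_\e$. Its Laplace transform is $L^{a(z)}\tilde\Psi(z)$, where $\log\tilde\Psi$ is a quadratic polynomial. By (a), this polynomial agrees, up to $O(1/L)$ in each coefficient, with the second-order Taylor polynomial of $\log\Psi$ at $0$. Fourier inversion shows that $\tilde f$ satisfies \eqref{e.density} with $\tilde\Psi$ in place of $\Psi$. Taking $n=2$, we get
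\[
|f_\e(x)-\tilde f(x)|\le Cg_\e(x)\big(|\lambda|^3+|\lambda|\sigma^{-2}+\sigma^{-4}\big),\qquad|\lambda|\le1.
\]
Under $g_\e$ the variable $\lambda$ has law $N(0,\sigma^{-2})$, so the right side has integral $O(\sigma^{-3})$. By \eqref{e.markov} and its Gaussian analogue, both laws give mass $O(L^{-1/2})$ to $|\lambda|>1$. This proves the second bound in (b). The first follows because, by (a), $\tilde f$ and $g_\e$ are at total variation distance $O(1/\sigma)$. \qed

\section{Moments}\label{a.moments}

We recall the formula for $\cQ^{[n]}$ from \cite[Theorem~1.1]{GQT21}, in the form given in \cite[Appendix~B]{GT26}. For a pair $\alpha\subset[n]$, let $\iota_\alpha:\R^{2(n-1)}\to\R^{2n}$ place both particles of $\alpha$ at a common point $y_{\mathrm c}$ and keep the other coordinates. Put $\jfn(u):=J'(u)=\int_0^\infty u^{v-1}e^{\theta v}\Gamma(v)^{-1}\dd v$, and define the kernels
\begin{gather*}
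\cP_\alpha(u,y,x):=p_u^{\otimes n}(\iota_\alpha y-x),\qquad\cP_{\alpha\alpha'}(u,y,y'):=p_u^{\otimes n}(\iota_\alpha y-\iota_{\alpha'}y'),\\
\cJ_\alpha(u,y,y'):=4\pi\,\jfn(u)\,p_{u/2}(y_{\mathrm c}-y'_{\mathrm c})\prod_{l\notin\alpha}p_u(y_l-y'_l).
\end{gather*}
Then $\cQ^{[n]}=\cP+\sum_{\vec\alpha}\cR_{\vec\alpha}$. The sum is over sequences of pairs $\vec\alpha=(\alpha_1,\dots,\alpha_m)$ with $m\ge1$ and $\alpha_l\ne\alpha_{l+1}$, and
\begin{equation}\label{e.diagram}
\cR_{\vec\alpha}(u):=\int_{u_0+\dots+u_{2m}=u}\cP_{\alpha_1}(u_0)^*\cJ_{\alpha_1}(u_1)\cP_{\alpha_1\alpha_2}(u_2)\cdots\cJ_{\alpha_m}(u_{2m-1})\cP_{\alpha_m}(u_{2m})\,\dd\vec u.
\end{equation}
The operator $\cW^{[n]}$ is the sum of the $\cR_{\vec\alpha}$ whose pairs cover $[n]$; these have $m\ge\lceil n/2\rceil$. On the unweighted $L^2$ spaces, for $u>0$ and $\alpha\ne\alpha'$,
\begin{equation}\label{e.L2}
\norm{\cP_\alpha(u)}\le Cu^{-1/2},\qquad\Big\Vert\int_0^u\cP_{\alpha\alpha'}(u')\,\dd u'\Big\Vert\le C,\qquad\norm{\cJ_\alpha(u)}\le4\pi\,\jfn(u).
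\end{equation}
The first two bounds are in \cite[Section~2.1]{Tsa24} (see also \cite[Lemma~8.2]{GQT21}), and the third holds because the heat semigroup is a contraction.

The proof below absorbs a weight by dilating time, as in \cite{ST24}, and averages over the dilation, as in \cite[Section~3]{GT26}.

\begin{proof}[Proof of Lemma~\ref{l.op}]
Since $t\ge s+\frac34u$, the Cauchy--Schwarz inequality gives
\[
\frac{|x'|^2}{4t}\le\frac{|x|^2}{4s}+\frac{|x-x'|^2}{3u},\qquad x,x'\in\R^{2n}.
\]
As $t\le4s$, the norm from $\cH_t$ to $\cH_s$ of a nonnegative kernel $\mathcal T(x,x')$ is therefore at most $2^n$ times the unweighted $L^2$ operator norm of $e^{|x-x'|^2/3u}\mathcal T(x,x')$. For $\mathcal T=\cP(u)$ this kernel is $3^n\cP(3u)$, which proves the first bound.

Each factor in \eqref{e.diagram} has a kernel of the form $\omega(u_l)e^{-|w_l|^2/2u_l}$, where $w_l\in\R^{2n}$ is the displacement of the $n$ particles during that step. For $\mu\in[3,6]$ we have $\omega(u_l)\le C\omega(\mu u_l)$, because $u\,\jfn(u)$ is increasing. We also have
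\[
e^{-|w_l|^2/2u_l}\le e^{-|w_l|^2/3u_l}\,e^{-|w_l|^2/2\mu u_l},\qquad\sum_l\frac{|w_l|^2}{u_l}\ge\frac{|x-x'|^2}u,
\]
the latter because the $w_l$ sum to $x'-x$. Changing variables to $\mu u_l$ gives
\[
e^{|x-x'|^2/3u}\,\cR_{\vec\alpha}(u,x,x')\le C^m\,\cR_{\vec\alpha}(\mu u,x,x').
\]
Average over $\mu\in[3,6]$, and then let each time variable range freely over $[0,6u]$. By positivity of the kernels, the right side is bounded by $C^m/u$ times the product of the $2m+1$ operators, each integrated over $[0,6u]$. Now \eqref{e.L2} gives
\[
\norm{\cR_{\vec\alpha}(u)}_{\cH_t\to\cH_s}\le\big(CJ(6u)\big)^m.
\]
There are at most $n^{2m}$ sequences of length $m$, and $J(6u)\le C/\ell$ for small $u$. Summing over $m\ge1$, or over $m\ge\lceil n/2\rceil$, proves the lemma for $u\le u_*$, where $u_*=u_*(n,\theta)>0$.

For $u_*<u\le1$, it suffices to bound the operators $\cQ^I(u)$ by a constant. Divide both $u$ and $[s,t]$ into $\lceil1/u_*\rceil$ equal parts. Each part satisfies the hypotheses, so the semigroup property completes the proof.
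\end{proof}

\section{Spatial decorrelation}\label{a.space}

We localize the polymer paths, as in \cite{CSZ20,KPZ26}.

\begin{proof}[Proof of Lemma~\ref{l.cov}]
By its definition, $\Xi_i$ is a sum of at most $Ck^r$ monomials $\prod_{l=1}^NX_l^{\pm z}$, with coefficients of modulus at most $C$ and with $N\le C$. Each $X_l$ has the form $f\Ld Z_{s,t}\Rd1$, where $[s,t]\subset[0,t_i]$ and $f$ is a probability density with $\int|x|^2f\le Ct_i$. By \eqref{e.apriori}, $\norm{X_l^{\pm1}}_q\le Ck^C$. It suffices to bound the covariance of two such monomials. Put $d:=|y-y'|$. We may assume $d^2\ge t_i$, since otherwise the Cauchy--Schwarz inequality suffices.

Let $\vec X(y)$ and $\vec X'(y')$ be the two vectors of factors. We claim that for functions $\Phi,\Phi'$ that are bounded by $1$ and $1$-Lipschitz,
\begin{equation}\label{e.BL}
\big|\Cov\big(\Phi(\vec X(y)),\Phi'(\vec X'(y'))\big)\big|\le Ct_i/d^2.
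\end{equation}
Consider first the stochastic heat equation with noise mollified on a scale much smaller than $d$. In the Feynman--Kac formula for $X_l(y)$, keep only the paths that stay within distance $d/3$ of $y$, and do the same at $y'$. The two restricted vectors depend on the white noise in disjoint regions, so they are independent. The restriction decreases each coordinate. The mean decrease is the probability that the Brownian path leaves the disc, which is at most $Ct_i/d^2$ by Doob's inequality. This proves \eqref{e.BL} for the mollified equation.

The bound passes to the SHF by the convergence in law in \cite[Proposition~1.5]{Tsa24}. That convergence extends from $C_c$ test functions to $f\otimes1$ by approximation in $L^1(\P)$, since all the flows have the heat kernel as their mean.

Finally, truncate every factor to $[\tau^{-1},\tau]$, where $\tau\ge1$. The truncated monomial has supremum and Lipschitz constant $\lesssim\tau^C$. By H\"older's and Markov's inequalities, the truncation changes the monomial by at most $Ck^C\tau^{-1/4}$ in $L^2(\P)$. So the covariance of the two monomials is $\lesssim k^C\tau^{-1/4}+\tau^Ct_i/d^2$. Take $\tau$ to be a small positive power of $d^2/t_i$.
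\end{proof}

\end{document}
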